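\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{informal}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\vn}[1]{{\vert\kern-0.23ex\vert\kern-0.23ex\vert #1\vert\kern-0.23ex\vert\kern-0.23ex\vert}}

\begin{document}
\title{The quenched Edwards--Wilkinson equation with white noise disorder at positive temperature}
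\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An elastic string driven by thermal space-time white noise and by a frozen random force, white in both position and height, is constructed. For every continuous initial condition, the solutions with mollified disorder converge in probability, without renormalisation, to a limit that does not depend on the mollifier. The proof runs a corrector argument on vanishing time windows and joins the windows using comparison and reversibility.
\end{abstract}

\tableofcontents

\section{Introduction}
An elastic string in a random medium at positive temperature is modelled by the quenched Edwards--Wilkinson equation
\begin{equation}\label{eq:main}
\partial_tu=\tfrac12\Delta u+\eta(x,u)+\beta(u)+\xi\quad\text{on }(0,\infty)\times\T,\qquad u_0=\psi .
\end{equation}
The height $u$ is real-valued and $\T=\R/\mathbb Z$. The thermal noise $\xi$ is a space-time white noise. The disorder $\eta$ is independent of $\xi$ and constant in time, and it is a white noise in the position $x\in\T$ and the height $a\in\R$. The function $\beta$ is typically a constant driving force or a linear restoring force. This is the basic continuum model of pinning and creep with random-field disorder \cite{BA,NF,CGL,W}.

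Equation \eqref{eq:main} has no evident meaning. It asks for the restriction of a planar white noise to a rough curve, and the curve depends on that noise. To our knowledge, no solution has been constructed. We give a construction, stated precisely in Theorem \ref{thm:main}.

\begin{informal}
Replace $\eta$ in \eqref{eq:main} by a mollification. As the mollification is removed, the solutions converge in probability for every continuous $\psi$. The limit is an adapted function of $\eta$ and $\xi$, and it does not depend on the mollifier.
\end{informal}

Butkovsky, Dareiotis and Gerencs\'er \cite{BDG} compare two heat equations with non-regular drift. They replace the drift by its conditional Gaussian average, control the resulting error by stochastic sewing \cite{Le}, and close the estimate by buckling on a short time interval. For \eqref{eq:main} the exponents are too poor for the stochastic sewing lemma to apply as it stands. We use correctors, built from similar Gaussian averages, to obtain a decomposition into a martingale and a compensator, and show that the randomness of $\eta$ makes the compensator smaller than power counting predicts. The estimate then buckles, but only on intervals that shrink with the mollification scale. A separate argument shows that the errors made on these intervals are not amplified afterwards.

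\subsection{Literature}
The regularising effect of $\xi$ on bounded measurable drifts $b(u)$ was found by Gy\"ongy and Pardoux \cite{GP}, who also used comparison arguments. For drifts of Besov regularity $\alpha<0$, Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $\alpha>-1$ and in some limiting cases, and weak existence for $\alpha>-3/2$. Butkovsky and Mytnik \cite{BM} proved weak uniqueness for $\alpha>-3/2$. These are the closest results in method. Under the scaling $(x,a)\mapsto(\lambda x,\lambda^{1/2}a)$ of the linear equation, $\eta$ behaves like a drift with $\alpha=-3/2$, which is outside all of these ranges. It is moreover a distribution in $x$. The Hilbert space results \cite{DFPR,ABGS} require a drift with values in $L_2(\T)$ and do not apply either.

Most rigorous work on interfaces in quenched media concerns regular obstacles or discrete models \cite{DDS,BT,BC}. Ground states for the white disorder considered here are studied in \cite{OPW}. Well-posedness of the quenched Edwards--Wilkinson equation is addressed by Matsuda and Yi \cite{MY}; as far as we know, their work concerns the equation without thermal noise.

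Several of our tools are borrowed. Writing an irregular drift through a corrector is the It\^o--Tanaka trick \cite{FGP}. The bounds for stationary solutions go back to Kipnis and Varadhan \cite{KV} and to Lyons and Zheng \cite{LZ}, and were used for singular SPDEs in \cite{GJ}. The invariance of the disorder under vertical shifts is a standard device in the physics literature \cite{NF,W}.

\subsection{Notation}
The norm and inner product of $L_2(\T)$ are $\|\cdot\|$ and $\scal{\cdot,\cdot}$, and $\partial=\partial_x$. We set $W_t(\phi)=\xi(\one_{[0,t]}\phi)$. The $\sigma$-algebra $\mathcal F_t$ is generated by $\eta$, $\psi$ and $(W_s)_{s\le t}$.

Let $A=\frac12(\Delta-1)$ and $\cP_r=e^{rA}$, with kernel $p_r\ge0$, and let $Q(r)=\int_0^r\|p_s\|^2ds$. For $r\in(0,1]$, $k\le2$ and $|x|\le1/2$ one has
\[
Q(r)\asymp\sqrt r,\quad \|\partial^kp_r\|\lesssim r^{-1/4-k/2},\quad\|\partial^kp_r\|_{L_1}\lesssim r^{-k/2},\quad(|x|+\sqrt r)p_r(x)\lesssim1 .
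\]
Convolution in the height variable with the centred Gaussian law of variance $v$ is denoted by $G_v$. The centred Gaussian measure on $\cC(\T)$ with covariance $(1-\Delta)^{-1}$ is denoted by $\gamma$. It has full support and Cameron--Martin space $H^1(\T)$.

For $k\in\cC_c^\infty(\R^2)$ put $k_\eps(x,a)=\eps^{-3/2}k(x/\eps,a/\sqrt\eps)$. A \emph{mollifier} is a function $\rho\in\cC_c^\infty(\R^2)$ with integral one that is even in $a$. The scale $\eps$ is always small. Constants $N$, and those implicit in $\lesssim$, may depend on the time horizon $T$, the moment order $q\ge2$, the deterministic drift, and bounds on the supports and finitely many derivatives of the mollifiers. They never depend on $\eps$.

\subsection{Formulation}
Let $\eta^\eps=\rho_\eps*\eta$, and let $u^\eps=u^\eps[\psi]$ be the mild solution of
\begin{equation}\label{eq:approx}
\partial_tu^\eps=\tfrac12\Delta u^\eps+\eta^\eps(x,u^\eps)+\beta(u^\eps)+\xi,\qquad u^\eps_0=\psi .
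\end{equation}
The field $\eta^\eps$ and each of its derivatives is bounded by $C_\eps(1+|a|)^{1/2}$, with a random $C_\eps$ that has all moments. So \eqref{eq:approx} is globally well-posed and satisfies the comparison principle.

For $f\in\cC(\T)$ let $I_f(x,a)=\one_{0<a<f(x)}-\one_{f(x)<a<0}$.

\begin{theorem}\label{thm:main}
Let $T>0$ and let $\beta\in\cC^1(\R)$ be nonincreasing with bounded derivative.
\begin{enumerate}
\item[(i)] For every $\psi\in\cC(\T)$ there is an adapted random field $u=u[\psi]$, which does not depend on $\rho$, such that
\[
\lim_{\eps\to0}\ \sup_{(t,x)\in[0,T]\times\T}\E\big(1\wedge|u^\eps_t(x)-u_t(x)|\big)=0 .
\]
The map $\psi\mapsto u[\psi]$ preserves order, and $\E|u_t[\psi](x)-u_t[\psi'](x)|\le2\|\psi-\psi'\|_\infty$.
\item[(ii)] Let $(\eta,\psi)$ be independent of $\xi$, with law absolutely continuous with respect to $\mathrm{Law}(\eta)\otimes\gamma$. Then $u^\eps$ converges in probability in $\cC([0,T]\times\T)$ to a limit $u$ that does not depend on $\rho$. For $t\le T$ and $\phi\in\cC^\infty(\T)$,
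\begin{equation}\label{eq:weak}
\scal{u_t-\psi,\phi}=\int_0^t\big(\tfrac12\scal{u_s,\Delta\phi}+\scal{\beta(u_s),\phi}\big)ds+\lim_{\eps\to0}\int_0^t\scal{\eta^\eps(\cdot,u_s),\phi}\,ds+W_t(\phi),
\end{equation}
where the limit is taken in probability.
\item[(iii)] Let $\beta(a)=-a/2$ and suppose in (ii) that, given $\eta$, the law of $\psi$ is proportional to $e^{2\eta(I_f)}\gamma(df)$. Then, given $\eta$, the process $u$ is stationary and reversible.
\end{enumerate}
\end{theorem}

\begin{remark}
By (iii) the disorder does not average out in the limit. The theorem can also be read as a universality result. Let $\Phi$ be white noise on $(\R/\eps^{-1}\mathbb Z)\times\R$ convolved with any fixed mollifier, and let $\partial_tU=\frac12\Delta U+\eps^{3/4}\Phi(x,U)+\xi$. Then $\eps^{1/2}U(t/\eps^2,x/\eps)$ has the law of a solution of \eqref{eq:approx} with $\beta=0$.
\end{remark}

\begin{remark}
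Uniqueness is meant in the sense that all mollifiers give the same limit. We do not prove uniqueness among all processes satisfying \eqref{eq:weak}. Continuity of paths and the identity \eqref{eq:weak} are proved only for the initial conditions in (ii). The rate in Proposition \ref{prop:cauchy} is not optimised.
\end{remark}

\section{Estimates on the disorder and the Gibbs dynamics}
Except in Lemma \ref{lem:comparison} and Section \ref{sec:proof}, we assume that the equation is \emph{confined}:
\begin{equation}\label{eq:confined}
\beta(a)=-a/2+b(a),\qquad\text{with $b$ and $b'$ bounded.}
\end{equation}

\subsection{Definitions}
Fix two mollifiers $\rho^0,\rho^1$ and $\theta\in[0,1]$. All estimates are uniform in $\theta$. Put
\[
F=\big((1-\theta)\rho^0+\theta\rho^1\big)_\eps*\eta,\qquad H=\partial_\theta F=(\rho^1-\rho^0)_\eps*\eta,
\]
and $\fb(f)(x)=F(x,f(x))+b(f(x))$. Until Section \ref{sec:proof}, $u$ denotes the solution of
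\begin{equation}\label{eq:u}
du=(Au+\fb(u))\,dt+dW,\qquad u_0=\psi .
\end{equation}
Define
\[
\cU(f)=\int_\T\int_0^{f(x)}\big(F(x,a)+b(a)\big)da\,dx,\qquad Z=\int e^{2\cU}d\gamma,\qquad\varrho=e^{2\cU}/Z,\qquad\nu=\varrho\gamma .
\]
For fixed $\eta$, equation \eqref{eq:u} is a gradient system with a regular potential. We use the classical facts that it is reversible with respect to $\nu$, and that its Dirichlet form is the closure of $\frac12\int\|Dg\|^2d\nu$ on smooth cylinder functions $g$; see \cite{Fu} and \cite[Ch.~12]{DZ}.

We work with two laws of $(\eta,\psi,\xi)$. Under $\bP_0$ the three are independent and $\psi$ has law $\gamma$. Under $\bP=\varrho(\psi)\bP_0$ the conditional law of $\psi$ given $\eta$ is $\nu$, so $u$ is stationary. For a functional $X=X(\eta,f)$ we write $\vn X_q=\|X(\eta,\psi)\|_{L_q(\bP_0)}$. Expectation over $\eta$ for a fixed profile $f$ is denoted by $\E_\eta$.

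\begin{lemma}\label{lem:density}
The $\vn\cdot_q$-norms of $e^{\pm2\cU}$, $Z^{\pm1}$ and $\varrho^{\pm1}$ are $\lesssim1$. If $\varrho^*$ is defined as $\varrho$ but with $\eta$ in place of $F$, then $\vn{\varrho-\varrho^*}_q\lesssim\eps^{1/4}$. For every $t$ and every functional $X$,
\begin{equation}\label{eq:transfer}
\|X(\eta,u_t)\|_{L_q(\bP)}\lesssim\vn X_{2q}.
\end{equation}
\end{lemma}
\begin{proof}
For fixed $f$, the part of $\cU(f)$ that involves $F$ is $\eta$ tested against a mollification of $I_f$. It is a centred Gaussian with variance $\lesssim\|f\|_\infty$. The remaining part is $\lesssim\|f\|_\infty$. Since $\|f\|_\infty$ has Gaussian tails under $\gamma$, the bounds on $e^{\pm2\cU}$ follow. Those on $Z^{\pm1}$ and $\varrho^{\pm1}$ follow by Jensen's and H\"older's inequalities. Next,
\[
\|I_f(\cdot+(x,a))-I_f\|^2_{L_2(\T\times\R)}\lesssim\|f(\cdot+x)-f\|_{L_1}+|a|,
\]
and the right-hand side has $L_q(\gamma)$-norm $\lesssim|x|^{1/2}+|a|$. So replacing $F$ by $\eta$ changes $\cU$ by $O(\eps^{1/4})$ in every $\vn\cdot_q$, which gives the second claim. Stationarity and the Cauchy--Schwarz inequality give \eqref{eq:transfer}.
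\end{proof}

For a smooth field $B$ on $\T\times\R$, $j\in\{0,1,\dots\}$ and $r\in[0,1]$ we set
\begin{equation}\label{eq:germ}
B^{(j)}_r(y)=B^{(j)}_r(y;f)=\big(G_{Q(r)}\partial_a^jB\big)\big(y,\cP_rf(y)\big),\qquad\kappa=\kappa(r)=\eps+\sqrt r .
\end{equation}
This is the mean of $\partial_a^jB(y,\cdot)$ along the \emph{linear} equation started from $f$ and run for time $r$. It is the conditional Gaussian average from which the germs of \cite{BDG} are built. We abbreviate $V=F_0^{(1)}$ and $K=H_0^{(0)}$, and define
\begin{align*}
\chi&=\int_0^{\eps^{3/2}}\cP_rF^{(1)}_r\,dr,&\bar V&=\cP_{\eps^{3/2}}F^{(1)}_{\eps^{3/2}},&\Gamma\phi&=\int_0^{\eps^{3/2}}\cP_r\big(F^{(2)}_r\cP_r\phi\big)dr,\\
\Psi&=\int_0^{\eps}\cP_rH^{(0)}_r\,dr,&\bar K&=\cP_\eps H^{(0)}_\eps,&\Theta\phi&=\int_0^{\eps}\cP_r\big(H^{(1)}_r\cP_r\phi\big)dr .
\end{align*}
The symmetric operators $\Gamma$ and $\Theta$ are the derivatives of $\chi$ and $\Psi$ with respect to $f$.

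\subsection{Gaussian bounds}
\begin{lemma}\label{lem:linear}
Let $B=k_\eps*\eta$ with $k\in\cC_c^\infty(\R^2)$. Uniformly in $f$ and $y$,
\begin{equation}\label{eq:lin1}
\big(\E_\eta|B_r^{(j)}(y)|^2\big)^{1/2}\lesssim\eps^{-1/2}\kappa^{-1/4-j/2},\qquad\big(\E_\eta\scal{\phi,B_r^{(j)}}^2\big)^{1/2}\lesssim\kappa^{-1/4-j/2}\|\phi\| .
\end{equation}
By Gaussianity the same bounds hold for $\vn\cdot_q$. For $r\ge\eps^2$ one also has
\begin{equation}\label{eq:lin2}
\vn{\scal{\phi,H_r^{(j)}}}_q\lesssim\eps\kappa^{-1/4-j/2}\big(\|\partial\phi\|+\kappa^{-1}\|\phi\|\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $m=G_{Q(r)}\partial_a^jk_\eps$, so that $B^{(j)}_r(y)$ is $\eta$ tested against $m(y-\cdot,\cP_rf(y)-\cdot)$. Put the derivatives on $k_\eps$ if $Q(r)\le\eps$, and on the Gaussian kernel otherwise. This gives
\[
\|m(x,\cdot)\|_{L_2(\R)}\lesssim\eps^{-1}\one_{|x|\le N\eps}\,\kappa^{-1/4-j/2}.
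\]
The first bound in \eqref{eq:lin1} is now immediate. The second follows from Minkowski's inequality in $a$ and Young's inequality in $x$.

The function $\rho^1-\rho^0$ has integral zero and is even in $a$. Hence it equals $\partial_xk^1+\partial_a^2k^2$ with $k^1,k^2\in\cC_c^\infty(\R^2)$, and $H=\eps(\partial_xB+\partial_a^2\tilde B)$ with $B=k^1_\eps*\eta$ and $\tilde B=k^2_\eps*\eta$. Integration by parts in $y$ gives
\[
\eps^{-1}\scal{\phi,H_r^{(j)}}=-\scal{\partial\phi,B_r^{(j)}}-\scal{\phi\,\partial\cP_rf,B_r^{(j+1)}}+\scal{\phi,\tilde B_r^{(j+2)}} .
\]
Apply \eqref{eq:lin1} for fixed $f$. Then use $\|\partial\cP_rf(y)\|_{L_q(\gamma)}\lesssim r^{-1/4}\lesssim\kappa^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:correctors}
Uniformly in $y\in\T$ and $s\in(0,1]$,
\begin{gather}
\vn{\chi(y)}_q\lesssim\eps^{9/16},\qquad\vn{\partial\chi(y)}_q\lesssim\eps^{-1/4},\qquad\vn{\bar V(y)}_q\lesssim\eps^{-15/16},\label{eq:c1}\\
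\vn{\chi V(y)}_q+\vn{\Gamma\fb(y)}_q\lesssim\eps^{-11/16},\qquad\vn{\,\sup_{|g|\le1}\|\Gamma(g\phi)\|\,}_q\lesssim\eps^{1/16}\|\phi\|,\label{eq:c2}\\
\vn{\Psi(y)}_q\lesssim\eps^{9/8},\qquad\vn{A\cP_s\Psi(y)}_q\lesssim\eps s^{-9/10},\label{eq:c3}\\
\vn{\scal{\phi,\bar K}}_q\lesssim\eps^{3/8}\|\phi\|,\qquad\vn{\,\|\Theta\phi\|\,}_q\lesssim\eps^{3/4}\|\phi\|.\label{eq:c4}
\end{gather}
\end{lemma}
\begin{proof}
Use the first bound of \eqref{eq:lin1} for $r\le\eps^2$. For $r>\eps^2$, use the second bound of \eqref{eq:lin1} and \eqref{eq:lin2} with $\phi=p_{r/2}(y-\cdot)$. This yields
\[
\vn{\cP_{r/2}F_r^{(1)}(y)}_q\lesssim\kappa^{-5/4},\qquad\vn{\cP_{r/2}H_r^{(0)}(y)}_q\lesssim\eps\kappa^{-7/4}.
\]
The remaining factor $\cP_{r/2}$ costs $r^{-1/2}$ when combined with $\partial$. When combined with $A\cP_s$ it costs $(s+r)^{-1}\le s^{-9/10}r^{-1/10}$. Integrating in $r$ gives \eqref{eq:c1} and \eqref{eq:c3}.

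By \eqref{eq:lin1} we have $\vn{V(y)}_q\lesssim\eps^{-5/4}$, $\vn{\fb(y)}_q\lesssim\eps^{-3/4}$ and
\[
\int_0^{\eps^{3/2}}\sup_y\vn{F_r^{(2)}(y)}_q\,dr\lesssim\eps^{-1/2}\eps^{9/16}=\eps^{1/16}.
\]
Then \eqref{eq:c2} follows from H\"older's and Minkowski's inequalities, using $|\cP_r(g\phi)|\le\cP_r|\phi|$.

The bound on $\bar K$ is \eqref{eq:lin2} with $r=\eps$ and test function $\cP_\eps\phi$. Finally,
\[
\Theta\phi(z)=\int_0^\eps\scal{\phi_{r,z},H_r^{(1)}}\,dr,\qquad\phi_{r,z}=p_r(z-\cdot)\cP_r\phi .
\]
The range $r\le\eps^2$ contributes $\lesssim\eps^2\eps^{-5/4}\|\phi\|$ by \eqref{eq:lin1}. For $r>\eps^2$ we have
\[
\int_\T\big(\|\partial\phi_{r,z}\|^2+\kappa^{-2}\|\phi_{r,z}\|^2\big)dz\lesssim\kappa^{-3}\|\phi\|^2 .
\]
So by \eqref{eq:lin2} this range contributes $\lesssim\int_{\eps^2}^\eps\eps\kappa^{-9/4}dr\,\|\phi\|\lesssim\eps^{3/4}\|\phi\|$.
\end{proof}

The next lemma treats two products that are not small pointwise. They become small after averaging in space.

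\begin{lemma}\label{lem:quadratic}
Let $\tilde F=\tilde\rho_{\tilde\eps}*\eta$, where $\tilde\rho$ is a mollifier and $\tilde\eps\in[\eps^2,\eps]$. Then
\[
\vn{\scal{\phi\chi,K}}_q+\vn{\scal{\Theta\phi,\tilde F_0^{(0)}}}_q\lesssim\eps^{1/4}\|\phi\| .
\]
\end{lemma}
\begin{proof}
Both quantities have the form $X=\scal{Y,B_0^{(0)}}$, where $Y$ and $B$ are linear in $\eta$. We bound $X-\E_\eta X$ and $\E_\eta X$ separately.

\emph{Step 1: the fluctuation.} For fixed $f$ write $\scal{g,Y}=\eta(T_Yg)$ and $\scal{g,B_0^{(0)}}=\eta(T_Bg)$, with operators $T_Y,T_B\colon L_2(\T)\to L_2(\T\times\R)$. Then $X-\E_\eta X$ lies in the second Wiener chaos, and its standard deviation is at most
\[
\sqrt2\,\|T_BT_Y^*\|_{\mathrm{HS}}\le\sqrt2\,\|T_B\|_{\mathrm{op}}\big(\E_\eta\|Y\|^2\big)^{1/2}.
\]
By \eqref{eq:lin1}, $\|T_B\|_{\mathrm{op}}\lesssim\eps^{-1/4}$ in the first case and $\|T_B\|_{\mathrm{op}}\lesssim\tilde\eps^{-1/4}\le\eps^{-1/2}$ in the second. Hypercontractivity, \eqref{eq:c1} and \eqref{eq:c4} now bound $\vn{X-\E_\eta X}_q$ by $N\eps^{5/16}\|\phi\|$ and $N\eps^{1/4}\|\phi\|$, respectively.

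\emph{Step 2: the mean.} In both cases $\E_\eta X$ is the integral, over $r$ in a subinterval of $[0,\eps]$, of
\[
m_r(f)=\int_\T\int_\T\phi_r(y,x)\,p_r(x)\,(G_{Q(r)}\partial_aC)\big(x,\cP_rf(y+x)-f(y)\big)\,dy\,dx .
\]
In the first case $\phi_r(y,x)=\phi(y)$ and $C(x,a)=\E[F(x,a)H(0,0)]$. In the second case $\phi_r(y,x)=\cP_r\phi(y+x)$ and $C(x,a)=\E[H(x,a)\tilde F(0,0)]$. In either case $C=k_\eps$, where $k$ is even in $a$ and belongs to a bounded set of $\cC_c^\infty(\R^2)$.

Evenness makes $m_r$ an odd function of $f$, so $\int m_r\,d\gamma=0$. As in Lemma \ref{lem:linear},
\[
\sup_a|G_{Q(r)}\partial_a^2C(x,a)|\lesssim\eps^{-1}\one_{|x|\le N\eps}\,\kappa^{-3/2}.
\]
For $g\in H^1(\T)$ we have $\|\cP_rg(\cdot+x)-g\|\lesssim(|x|+\sqrt r)\|g\|_{H^1}$. Since $(|x|+\sqrt r)p_r(x)\lesssim1$, the Cauchy--Schwarz inequality in $y$ gives
\[
|m_r(f+g)-m_r(f)|\lesssim\kappa^{-3/2}\|\phi\|\,\|g\|_{H^1}.
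\]
Gaussian concentration yields $\|m_r\|_{L_q(\gamma)}\lesssim\kappa^{-3/2}\|\phi\|$. It remains to note that $\int_0^\eps\kappa^{-3/2}dr\lesssim\eps^{1/4}$.
\end{proof}

\subsection{Consequences of reversibility and comparison}
\begin{lemma}\label{lem:holder}
Under both $\bP$ and $\bP_0$, for $s,t\le T$ and with $N$ independent of $q$,
\[
\|u_t(x)-u_s(y)\|_{L_q}\le N\sqrt q\,\big(|t-s|^{1/4}+|x-y|^{1/2}\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:density} and the Cauchy--Schwarz inequality it suffices to work under $\bP$. For $s=t$ the bound follows in the same way from the corresponding bound under $\gamma$.

Let $\phi$ be smooth. Write \eqref{eq:u} tested against $\phi$, both for $u$ and for its time reversal, and subtract. The drifts cancel, so $2\scal{u_t-u_s,\phi}$ is the difference of two centred Gaussian variables, each of variance $|t-s|\|\phi\|^2$. For $|t-s|\le1$ take $\phi$ to be $p_{|t-s|}(x-\cdot)$ normalised to integral one, and combine this with the spatial bound.
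\end{proof}

Put $\hat V_t=V(u_t)+b'(u_t)$, and let $J_{s,t}$ be the solution operator of $\partial_tv=Av+\hat Vv$. It preserves positivity. The potential $\hat V$ has size $\eps^{-5/4}$, but the following bound is uniform in $\eps$.

\begin{lemma}\label{lem:J}
If $s\le t$ and $X$ is an $\mathcal F_s$-measurable $L_2(\T)$-valued random variable, then
\[
\bE\|J_{s,t}X\|_{L_1(\T)}\le\big(\bE\|X\|^2\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
By Jensen's inequality it suffices to prove this for fixed $\eta$. Let $T_t$ be the transition semigroup of \eqref{eq:u}, and put
\[
g(f)=\scal{f,1},\qquad\zeta_r(f)=\E[J_{0,r}^*1\,|\,u_0=f],\qquad e(r)=\int\|\zeta_r\|^2d\nu .
\]
Since $\sup_{[0,t]\times\T}|u|$ has Gaussian tails and $\partial_aF$ grows sublinearly, $J$ has all moments. In particular $e$ is continuous, and $e(0)=1$.

The Malliavin derivative of $g(u_t)$ at time $r$ is $J_{r,t}^*1$. The Clark--Ocone formula and stationarity therefore give
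\[
\|g\|^2_{L_2(\nu)}-\|T_tg\|_{L_2(\nu)}^2=\int_0^te(r)\,dr .
\]
The semigroup is symmetric, so by the spectral theorem the left-hand side is concave in $t$. Hence $e\le1$. By positivity of $J$ and the Markov property,
\[
\E\|J_{s,t}X\|_{L_1}\le\E\scal{|X|,J^*_{s,t}1}=\E\scal{|X|,\zeta_{t-s}(u_s)}\le\big(\E\|X\|^2\big)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $\beta$ be as in Theorem \ref{thm:main}, not necessarily confined.
\begin{enumerate}
\item[(a)] If $\psi$ is deterministic, $c>0$, and $\|\psi'-\psi\|_\infty\le c$ almost surely, then
\[
\E|u^\eps_t[\psi](x)-u^\eps_t[\psi'](x)|\le2c .
\]
\item[(b)] For every $\cC(\T)$-valued $\psi$, the variables $\sup_{t\le T}\|u_t^\eps[\psi]\|_\infty$ are tight as $\eps\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Both solutions lie between $u^\eps[\psi-c]$ and $u^\eps[\psi+c]$. The process $u^\eps[\psi+c]-2c$ starts from $\psi-c$ and has drift $\eta^\eps(x,\cdot+2c)+\beta(\cdot+2c)$. Replacing $\beta(\cdot+2c)$ by $\beta$ can only increase it. The resulting process has the law of $u^\eps[\psi-c]$, because the law of $\eta$ is invariant under vertical shifts. Taking expectations gives the claim.

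(b) Let $c\ge1\vee4|\beta(0)|$ and $E_c=\{f:\|f+3c/4\|_\infty\le c/16\}$. The Cameron--Martin theorem gives $\gamma(E_c)\ge e^{-Nc^2}$. Let $v$ solve \eqref{eq:u} with $b=0$ and $F=\eta^\eps(\cdot,\cdot+c)$, from an independent initial condition with law $\gamma(\cdot\,|\,E_c)$. By Lemma \ref{lem:holder} and Kolmogorov's criterion,
\[
\mathbb P\Big(\sup_{t\le t_0}\|v_t-v_0\|_\infty>c/8\Big)\le N\exp\big(Nc^2-c^2/(Nt_0^{1/4})\big)\le Ne^{-c^2}
\]
for a small $t_0>0$ that depends on neither $c$ nor $\eps$.

Outside this event, $U=c+v$ satisfies $U_0\ge c/8$ and takes values in $[0,c/2]$ on $[0,t_0]$. It solves \eqref{eq:approx} with $\beta(U)$ replaced by $(c-U)/2$, and $(c-U)/2\ge c/4\ge\beta(U)$. So it is a supersolution. Thus $\psi\le c/8$ implies $u^\eps\le c/2$ on $[0,t_0]$. Repeat the argument with $4c,16c,\dots$ on the following intervals of length $t_0$, and let $c\to\infty$. The lower bound is symmetric.
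\end{proof}

\section{The corrector strategy}
\subsection{Overview}
The power counting in this subsection is only motivation. Following \cite{BDG}, one would approximate the drift integral over $[s,t]$ by the germ
\[
\mathcal A_{s,t}=\int_s^t\cP_{t-r}F^{(0)}_{r-s}(\cdot\,;u_s)\,dr .
\]
Uniformly in $\eps$, this germ has size $|t-s|^{5/8}$, and its derivative with respect to $u_s$ has size $|t-s|^{3/8}$. The conditional defect $\E[\delta\mathcal A|\mathcal F_s]$ has the size of their product, namely $|t-s|$. The stochastic sewing lemma needs an exponent above $1$ for the defect. To compare two solutions it would also need an exponent above $1/2$ for the derivative. Both requirements fail.

We therefore compare only two mollifications at the same scale $\eps$. The derivative $w=\partial_\theta u$, taken with $\psi$ fixed, solves
\begin{equation}\label{eq:w}
\partial_tw=Aw+\hat Vw+K,\qquad w_0=0,
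\end{equation}
where from now on all functionals are evaluated at $f=u_t$. Lemma \ref{lem:sewing} splits $V$ and $K$ into a corrector, a martingale and a compensator. The critical terms are $\Theta\fb$ and $\chi K$, and Lemma \ref{lem:quadratic} makes them small. On a window of length $h$ slightly larger than $\eps$, the estimate then buckles and gives $|w|\ll h$. By Lemma \ref{lem:J} the errors of the $T/h$ windows simply add up.

\subsection{Estimate on a short window}
\begin{lemma}\label{lem:sewing}
Under $\bP$ one has
\begin{align}
d\chi&=\big(-V+\bar V-A\chi+\Gamma\fb\big)dt+\Gamma\,dW,\label{eq:dchi}\\
d\Psi&=\big(-K+\bar K-A\Psi+\Theta\fb\big)dt+\Theta\,dW .\label{eq:dpsi}
\end{align}
These identities remain true if $u$ solves \eqref{eq:u} with another mollified disorder, provided $\fb$ denotes the drift of that equation.
\end{lemma}
\begin{proof}
Let $B\in\{F,H\}$ and $r>0$. The process $t\mapsto\cP_ru_t(y)$ is a semimartingale with drift $A\cP_ru_t(y)+\cP_r\fb(y)$ and quadratic variation $Q'(r)\,dt$. It\^o's formula gives
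\[
dB_r^{(j)}=\big(B_r^{(j+1)}A\cP_ru+\tfrac12Q'(r)B_r^{(j+2)}\big)dt+B_r^{(j+1)}\cP_r(\fb\,dt+dW).
\]
The first bracket equals $\partial_rB_r^{(j)}$. Apply $\cP_r$, integrate over $r\in[r_0,r_1]$ with $r_1=\eps^{3/2}$ or $r_1=\eps$, and use
\[
\cP_r\partial_rB_r^{(j)}=\partial_r\big(\cP_rB_r^{(j)}\big)-A\cP_rB_r^{(j)}.
\]
The functions $B_r^{(j)}$ are H\"older continuous in $y$, uniformly in $r$. So we may let $r_0\to0$, and $\chi$ and $\Psi$ are twice continuously differentiable in $y$.
\end{proof}

We now fix
\[
h=\eps^{19/20},\qquad L=h\eps^{1/100},\qquad\tau=h\wedge\inf\{t:\|w_t\|_\infty\ge L\}.
\]

\begin{proposition}\label{prop:window}
For every $n\in\mathbb N$ one has $\bP(\tau<h)\lesssim_n\eps^n$.
\end{proposition}
\begin{proof}
Let $z=(1+\chi)w+\Psi$. The process $w$ has finite variation in time, and
\[
\chi Aw-wA\chi=A(\chi w)-\partial(w\,\partial\chi)+\tfrac12\chi w .
\]
When we combine \eqref{eq:w}, \eqref{eq:dchi} and \eqref{eq:dpsi}, the terms $Vw$ and $K$ cancel, and we get
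\[
dz=\big(Az-2A\Psi-\partial(w\,\partial\chi)+Mw+\Xi\big)dt+(w\Gamma+\Theta)\,dW,
\]
where
\[
M=\tfrac12\chi+(1+\chi)b'(u)+\chi V+\bar V+\Gamma\fb,\qquad\Xi=\chi K+\Theta\fb+\bar K .
\]
By Lemmas \ref{lem:correctors} and \ref{lem:quadratic} and the boundedness of $b$ and $b'$,
\begin{equation}\label{eq:MXi}
\vn{M(y)}_q\lesssim\eps^{-15/16},\qquad\vn{\scal{\phi,\Xi}}_q\lesssim\eps^{1/4}\|\phi\| .
\end{equation}

Fix $t\le h$ and $x\in\T$, and put $\phi_s=p_{t-s}(x-\cdot)$. Since $z_0=\Psi_0$, the mild form of the equation for $z$ reads
\begin{align*}
w_t(x)={}&-\chi_t(x)w_t(x)-\Psi_t(x)+\cP_t\Psi_0(x)-2\int_0^tA\cP_{t-s}\Psi_s(x)\,ds\\
&+\int_0^t\big(\scal{\partial\phi_s,w_s\partial\chi_s}+\scal{\phi_s,M_sw_s}+\scal{\phi_s,\Xi_s}\big)ds+\int_0^t\scal{\Gamma_s(w_s\phi_s)+\Theta_s\phi_s,dW_s}.
\end{align*}
On $\{t\le\tau\}$ we may replace $w_s$ on the right by $w_s\one_{s\le\tau}$, which is bounded by $L$. We estimate each term in $L_q(\bP)$ by \eqref{eq:transfer}, Lemma \ref{lem:correctors} and \eqref{eq:MXi}, together with the Minkowski and Burkholder--Davis--Gundy inequalities. Recall that $\|\phi_s\|\lesssim(t-s)^{-1/4}$ and $\|\partial\phi_s\|_{L_1}\lesssim(t-s)^{-1/2}$.

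The four terms that contain $w$ contribute, in order of appearance,
\[
L\big(\eps^{9/16}+h^{1/2}\eps^{-1/4}+h\eps^{-15/16}+h^{1/4}\eps^{1/16}\big)\lesssim L\eps^{1/80}.
\]
The other terms contribute
\[
\eps^{9/8}+\eps h^{1/10}+h^{3/4}\eps^{1/4}+h^{1/4}\eps^{3/4}\lesssim h\eps^{1/80}.
\]
Hence, for every $q$,
\begin{equation}\label{eq:buckle}
\|\one_{t\le\tau}w_t(x)\|_{L_q(\bP)}\lesssim\eps^{1/400}L .
\end{equation}
So the assumed bound $L$ improves itself, and the estimate buckles.

To pass to the supremum, let $\tilde w$ solve
\begin{equation}\label{eq:wtilde}
\partial_t\tilde w=A\tilde w+\one_{t\le\tau}(\hat Vw+K),\qquad\tilde w_0=0 .
\end{equation}
Then $\tilde w=w$ on $[0,\tau]$, and $|\tilde w|\le L$ everywhere by the maximum principle. The forcing in \eqref{eq:wtilde} is pointwise $\lesssim\eps^{-5/4}$ in every $L_q(\bP)$. By Kolmogorov's criterion the same holds for the norm of $\tilde w$ in $\cC^{1/4}([0,h]\times\T)$. This norm is therefore at most $\eps^{-2}$ outside an event of probability $\lesssim\eps^n$.

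If the norm is at most $\eps^{-2}$ and $\tau<h$, then $|w_t(x)|\ge L/2$ at some point with $t\le\tau$ of a fixed grid of mesh $\eps^{13}$. The grid has $\lesssim\eps^{-26}$ points. A union bound and \eqref{eq:buckle} with large $q$ prove the claim.
\end{proof}

\subsection{Estimate on the whole time interval}
\begin{proposition}\label{prop:cauchy}
Let $u^0$ and $u^1$ be the solutions of \eqref{eq:u} for $\theta=0$ and $\theta=1$, with the same $\psi$ and $\xi$. Then
\[
\bE_0\sup_{[0,T]\times\T}|u^1-u^0|\lesssim\eps^{1/1100}.
\]
\end{proposition}
\begin{proof}
We first fix $\theta$ and show that
\begin{equation}\label{eq:wL1}
\sup_{t\le T}\bE\|w_t\|_{L_1(\T)}\lesssim\eps^{1/100}.
\end{equation}
We have $w_t=\int_0^tJ_{s,t}K_s\,ds$. Split $[0,t]$ into at most $T/h+1$ intervals of length at most $h$. By stationarity it suffices to show that
\[
\bE\Big\|\int_0^{h'}J_{s,t'}K_s\,ds\Big\|_{L_1}\lesssim L\qquad\text{whenever }h'\le h\wedge t'.
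\]
By \eqref{eq:w} and \eqref{eq:wtilde}, $(\partial_t-A-\hat V)(w-\tilde w)=\one_{t>\tau}(\hat V\tilde w+K)$. Therefore
\[
\int_0^{h'}J_{s,t'}K_s\,ds=J_{h',t'}\tilde w_{h'}+\int_0^{h'}J_{s,t'}\big[\one_{s>\tau}(\hat V_s\tilde w_s+K_s)\big]ds .
\]
The expression in square brackets is $\mathcal F_s$-measurable. By Lemma \ref{lem:J} and Proposition \ref{prop:window}, the expected $L_1$-norm is at most
\[
L+Nh\eps^{-5/4}\bP(\tau<h)^{1/4}\lesssim L .
\]
This proves \eqref{eq:wL1}.

The law $\bP$ depends on $\theta$, so we now return to $\bP_0$. The potential $\cU=\cU^\theta$ is affine in $\theta$. By convexity, for all $\theta\in[0,1]$,
\[
1/\varrho^\theta(\psi)\le\Lambda:=(Z^0+Z^1)\big(e^{-2\cU^0(\psi)}+e^{-2\cU^1(\psi)}\big),
\]
and $\vn\Lambda_q\lesssim1$. Let $v=u^1-u^0=\int_0^1w\,d\theta$. Then \eqref{eq:wL1} gives
\[
\bE_0\big[\Lambda^{-1}\|v\|_{L_1([0,T]\times\T)}\big]\lesssim\eps^{1/100}.
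\]
By Lemma \ref{lem:holder}, all moments of $\|v\|_{\cC^{1/5}([0,T]\times\T)}$ are $\lesssim1$. The claim follows from H\"older's inequality and the interpolation inequality $\|v\|_\infty\lesssim\|v\|_{L_1}^{1/11}\|v\|_{\cC^{1/5}}^{10/11}$.
\end{proof}

\subsection{Estimate for the drift}
The next bound is used only to show that the limit satisfies \eqref{eq:weak}.

\begin{lemma}\label{lem:drift}
Let $\phi\in\cC^\infty(\T)$, $t\le T$ and $\eps'\le\eps$. With a constant that may depend on $\phi$,
\[
\bE_0\Big|\int_0^t\scal{\phi,(\eta^\eps-\eta^{\eps'})(\cdot,u_s^{\eps'})}\,ds\Big|\lesssim\eps^{1/4}.
\]
\end{lemma}
\begin{proof}
We telescope over dyadic scales between $\eps'$ and $\eps$. It then suffices to treat a single difference $H$ at a scale $\eps\ge\eps'$, that is, to bound $\int_0^tX(u_s^{\eps'})\,ds$ with $X=\scal{\phi,K}$. By Lemma \ref{lem:density} it is enough to do so in $L_2$ for the stationary version of $u^{\eps'}$.

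Let $\tilde\eps=\eps'\vee\eps^2$. Denote by $\nu'$ and $\tilde\nu$ the Gibbs measures for $\eta^{\eps'}$ and $\eta^{\tilde\eps}$, and by $\tilde\fb$ the drift for $\eta^{\tilde\eps}$. Put
\[
R=\scal{\phi,\bar K}-\scal{A\phi,\Psi}+\scal{\Theta\phi,\tilde\fb},\qquad\varpi=d\tilde\nu/d\nu' .
\]
Lemmas \ref{lem:correctors} and \ref{lem:quadratic} give $\vn R_q\lesssim\eps^{1/4}$, and \eqref{eq:lin1} gives $\vn X_q\lesssim\eps^{-1/4}$. If $\tilde\eps=\eps'$, then $\varpi=1$. Otherwise $\vn{1-\varpi}_q\lesssim\eps^{1/2}$ by Lemma \ref{lem:density}. In the decomposition
\[
X=\varpi(X-R)+\varpi R+(1-\varpi)X,
\]
the last two terms are therefore $\lesssim\eps^{1/4}$ in every $\vn\cdot_q$. By \eqref{eq:transfer} the same holds for their time integrals.

For the first term, \eqref{eq:dpsi} says that the generator associated with $\tilde\nu$ maps $\scal{\phi,\Psi}$ to $R-X$. Hence, for smooth cylinder functions $g$,
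\[
\int\varpi(X-R)\,g\,d\nu'=\int(X-R)\,g\,d\tilde\nu=\frac12\int\scal{\varpi\Theta\phi,Dg}\,d\nu' .
\]
We use the Kipnis--Varadhan bound \cite{KV}: for a stationary reversible Markov process $v$ with Dirichlet form $\mathcal E$, if $Y$ is square integrable and $|\E[Yg(v_0)]|\le c\,\mathcal E(g)^{1/2}$ on a core, then $\E|\int_0^tY(v_s)ds|^2\le2tc^2$. For fixed $\eta$ it applies with $c^2=\frac12\int\|\varpi\Theta\phi\|^2d\nu'$. By \eqref{eq:c4} and Lemma \ref{lem:density}, the expectation of $c^2$ over $\eta$ is $\lesssim\eps^{3/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\emph{Step 1: confined equation, Gaussian initial condition.} For $s\in[1/2,1]$ we have $\rho_{s\eps}=(\rho_s)_\eps$, and the functions $\rho_s$ form a bounded family of mollifiers. Applying Proposition \ref{prop:cauchy} along dyadic scales gives
\begin{equation}\label{eq:rate}
\bE_0\sup_{[0,T]\times\T}|u^\eps-u^{\eps'}|\lesssim\eps^{1/1100}\qquad\text{for }\eps'\le\eps .
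\end{equation}
The same proposition bounds the difference between the solutions for two mollifiers. So $u^\eps$ converges uniformly in probability to an adapted continuous $u$ that does not depend on $\rho$.

Now test the equation for $u^{\eps'}$ against $\phi$, and use Lemma \ref{lem:drift} to replace $\eta^{\eps'}$ by $\eta^\eps$. Letting first $\eps'\to0$ and then $\eps\to0$ gives \eqref{eq:weak}. Convergence in probability survives an absolutely continuous change of measure, so (ii) holds for confined equations.

For (iii) take $b=0$. The approximations started from $\nu$ are stationary and reversible given $\eta$. By Lemma \ref{lem:density}, the joint law of $(\eta,\psi)$ converges in total variation to the one in (iii). So both properties pass to the limit.

\emph{Step 2: confined equation, arbitrary initial condition.} Let $\psi\in\cC(\T)$ and $c>0$. The ball $E=\{f:\|f-\psi\|_\infty\le c\}$ has positive $\gamma$-measure. Compare $u^\eps[\psi]$ with the solution started from an independent $\psi'$ with law $\gamma(\cdot\,|\,E)$. By Lemma \ref{lem:comparison}(a) and \eqref{eq:rate},
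\[
\sup_{t,x}\E\big|u^\eps_t[\psi](x)-u_t^{\eps'}[\psi](x)\big|\le4c+N\gamma(E)^{-1}\eps^{1/1100}\qquad\text{for }\eps'\le\eps .
\]
The same bound holds if the two solutions use different mollifiers. Letting $\eps\to0$ and then $c\to0$ gives the convergence in (i).

\emph{Step 3: removing the confinement.} For every $R>0$ there is a nonincreasing $\beta_R\in\cC^1(\R)$ of the form \eqref{eq:confined} that equals $\beta$ on $[-R,R]$. The solutions of \eqref{eq:approx} for $\beta$ and for $\beta_R$ agree on the event that the former stays in $[-R,R]$. By Lemma \ref{lem:comparison}(b), the probability of this event tends to one as $R\to\infty$, uniformly in $\eps$. So the Cauchy properties of Steps 1 and 2, the independence of $\rho$, and \eqref{eq:weak} all carry over to $\beta$.

Finally, order preservation and the Lipschitz bound in (i) follow by letting $\eps\to0$ in the comparison principle and in Lemma \ref{lem:comparison}(a). \qed

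\end{document}
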